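\documentclass[aps,prb,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Proof of liquid-liquid equilibrium for identical spheres\\ with a pair potential of finite range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every dimension $d\ge2$ and every $q\ge3$ we construct an isotropic pair potential, with a hard core and finite range, for which a one-component system passes on compression through a gas and $q-1$ distinct liquids. We prove that the density at least doubles at each transition. Each phase is homogeneous and isotropic and has exponentially decaying correlations, and no crystal is an equilibrium state anywhere along the way. The result holds in an interval of temperatures and survives small changes of the potential. No mean-field limit is taken.
\end{abstract}

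\maketitle

\section{Introduction}

A pure substance can have more than one liquid phase, as experiments on phosphorus show~\cite{katayama}. Hemmer and Stell obtained a second transition from a softened core, in the limit of an attraction of infinite range~\cite{hs}. Jagla~\cite{jagla} found by Monte Carlo simulation that identical spheres with a ramp potential of finite range have two coexisting liquids which are not preempted by freezing. Stability was checked by free energy calculations in two dimensions and by empirical freezing criteria in three. Later simulations confirmed and extended this picture~\cite{sim}, and found isotropic potentials with several liquid-liquid transitions~\cite{multi}.

Rigorous theory is well behind these findings. Coexistence in the continuum has been proved for mixtures of the Widom-Rowlinson type~\cite{wr,bkl}, for many-body interactions~\cite{lmp,drc}, and for a pair interaction that depends on a fixed partition of space into boxes~\cite{hjlp}. The closest results are two recent preprints by OpenAI~\cite{openai}, which construct radial pair potentials in three dimensions whose free energy has a first order singularity. Those potentials have infinite range, and their phases are not identified as fluids. For one species in Euclidean space with an isotropic pair potential of finite range, we know of no earlier proof of even one first order transition.

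Can equilibrium between two liquids be proved within this last class, which is the class studied in Ref.~\cite{jagla}? We show that it can, for any number of liquids, and we determine all periodic equilibrium states along the isotherm. The potential is designed for the purpose and is not the ramp. Narrow wells bind the particles into molecules of $q$ different sizes. (Small clusters held by a narrow shell also appear in Ref.~\cite{openai}.) The new ingredient is a rippled tail. A molecule responds coherently to ripples longer than itself and incoherently to shorter ones, so a single radial function acts differently on different pairs of species. We tune it so that on average like molecules do not interact and unlike molecules repel. The one-component system then behaves as a Widom-Rowlinson mixture. Following the idea of Bricmont, Kuroda and Lebowitz~\cite{bkl} for such mixtures, we analyze it by Pirogov-Sinai theory.

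\section{The model}

Fix $d\ge2$ and $q\ge3$. For an integer $L\ge1$, let $n(L)$ be the largest number of points in $\mathbb R^d$ whose squared mutual distances all belong to $\{1,\dots,L^2\}$. A cubic grid and a packing estimate give $(L/\sqrt d)^d\le n(L)\le(2L+1)^d$. Put $L_{a+1}=6dL_a$ and $n_a=n(L_a)$ for $a=1,\dots,q$. We take $L_1$ so large that
\begin{equation}
n_{a+1}\ge 8n_a,\qquad n_1>(d+1)(4L_q+1)^{d-1}.
\label{sizes}
\end{equation}

The potential involves the lengths
\[
\delta\ll\ell_1\ll\lambda_1\ll\ell_2\ll\dots\ll\ell_q\ll\lambda_q\ll\sigma\ll1,\qquad R=2\sqrt d+1 .
\]
With $r_0=\ell_1/2$ and $\mathcal D_a=\{\ell_a\sqrt j:\ j=1,\dots,L_a^2\}$, it is
\begin{equation}
V(r)=\begin{cases}
\infty & r<r_0,\\
-2(J+e_a)/(n_a-1) & \operatorname{dist}(r,\mathcal D_a)<\delta,\quad a=1,\dots,q,\\
B & \text{all other } r<\sigma,\\
m+\sum_{k=1}^q2\sqrt{c_k}\,\cos(r/\lambda_k) & \sigma\le r<R,\\
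0& r\ge R .
\end{cases}
\label{V}
\end{equation}
Thus there are a hard core, $q$ families of wells cut into a finite barrier, and a rippled tail. All parameters are finite. They are fixed in the course of the proof, before the thermodynamic limit is taken.

We work in the grand canonical ensemble at activity $e^{\mu-J}$, and absorb the inverse temperature $\beta$ into the potential. Let $\mathcal V$ be the set of radial potentials $v$ that are finite for $r>r_0$, vanish for $r\ge R+1$, and satisfy
\begin{equation}
v\ge V-1,\qquad \int_{\mathbb R^d}\big|e^{-v(|x|)}-e^{-V(|x|)}\big|\,dx<\epsilon_1 .
\label{class}
\end{equation}
For any $\epsilon_1>0$ this set contains $\beta V$ for all $\beta$ near $1$. The same is true if $V$ is replaced by a close bounded majorant that is smooth outside the core.

An equilibrium state means an infinite-volume Gibbs measure. We call it \emph{periodic} if it is invariant under some $d$-dimensional lattice of translations. We call it a \emph{fluid} if it is invariant under all translations, rotations and reflections, and the covariance of any two bounded local observables decays exponentially with their separation. The \emph{gas} is the fluid that extends to zero activity along the isotherm. A \emph{liquid} is a fluid separated from it by at least one first order transition.

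\section{Results}

\begin{theorem}
The parameters in (\ref{V}) and $\epsilon_1>0$ can be chosen so that for every $v\in\mathcal V$ there are numbers $-\infty=\mu_0<\mu_1<\dots<\mu_{q-1}<\mu_q=q$ with the following properties.
\begin{enumerate}
\item[(a)] For every real $\mu\in[\mu_{a-1},\mu_a]$ there is a fluid equilibrium state $\nu_a$.
\item[(b)] At $\mu=\mu_a$, $1\le a<q$, the densities of the two coexisting fluids satisfy $\rho_{a+1}\ge2\rho_a>0$.
\item[(c)] For every $\mu\le q$, each periodic equilibrium state is a mixture of the one or two fluids given by (a).
\end{enumerate}
For another choice of the well depths, $q$ fluids of different densities coexist at one temperature and activity.
\end{theorem}

Already $q=3$ gives a gas, a low density liquid and a high density liquid. Sections~\ref{mol} and~\ref{int} reduce the system to a mixture, and Secs.~\ref{con} and~\ref{sta} control the corrections. Coexistence is proved in Sec.~\ref{coe}, and stability against crystallization in Sec.~\ref{cry}.

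\subsection{Molecules}\label{mol}

A \emph{clique} is a finite set of points all of whose distances lie in the wells. It is \emph{pure} if it uses only one family of wells, and \emph{mixed} otherwise. We require that $\ell_{a+1}>4L_a\ell_a$, and that distinct elements of $\bigcup_{b>a}\mathcal D_b$ differ by more than $L_a\ell_a$. We also require $\delta<r_0$ and $\Delta:=2L_q\ell_q\le\sigma/8$. Every clique then has diameter at most $\Delta$.

\begin{lemma}\label{cliques}
For small $\delta$, a pure clique of family $a$ has at most $n_a$ points, and a mixed clique has fewer than $n_1$ points.
\end{lemma}

\begin{proof}
Cliques have bounded diameter and cardinality. By compactness it suffices to treat sets $S$ whose distances lie exactly in $\bigcup_a\mathcal D_a$. The pure case is then the definition of $n_a$.

Let $x,y$ be a closest pair in $S$, with $|x-y|\in\mathcal D_a$. Let $S_0$ consist of the points of $S$ within $L_a\ell_a$ of $x$. Its distances lie in $[\ell_a,\ell_{a+1})$, so it is pure. If $u\in S\setminus S_0$ and $x'\in S_0$, then $|u-x|$ and $|u-x'|$ belong to $\bigcup_{b>a}\mathcal D_b$ and differ by at most $L_a\ell_a$. They are therefore equal. Hence $S\setminus S_0$ lies in the hyperplane bisecting $x$ and $y$, and $S_0$ lies on a sphere about any such $u$.

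If $S$ lies in an affine subspace of dimension $j$, packing gives $|S_0|\le(2L_q+1)^j$, and $S\setminus S_0$ lies in a subspace of dimension $j-1$. By induction, a clique in a hyperplane has at most $d(2L_q+1)^{d-1}$ points.

Now let $S$ be mixed, so that some $u\in S\setminus S_0$ exists. For $x',x''\in S_0$,
\[
|(x'-x'')\cdot(x-u)|=\big|(x'-x'')\cdot\big(x-\tfrac12(x'+x'')\big)\big|\le\tfrac14|x'-x''|\,|x-u| .
\]
Projection along $x-u$ thus keeps the points of $S_0$ at least $\ell_a/2$ apart, so $|S_0|\le(4L_q+1)^{d-1}$. Adding the bound for $S\setminus S_0$ and using (\ref{sizes}) gives $|S|<n_1$.
\end{proof}

Join two particles if their distance is less than $\sigma$. A connected component that is a pure clique of family $a$ with exactly $n_a$ points is a \emph{molecule of species $a$}. All other particles are \emph{strays}. We write a molecule as $X=(a,x,\xi)$, where $x$ is the center of mass and the shape $\xi$ lists the positions relative to $x$. Its internal grand canonical weight has the form $z_a\,dx\,P_a(d\xi)$, where $P_a$ is a rotation invariant probability measure.

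For $v=V$ the internal energy is $-n_a(J+e_a)$. So $z_a$ is $e^{n_a(\mu+e_a)}$ times a positive configurational volume, and it does not depend on $J$ or $B$. Given $z_0>0$, we choose the $e_a$ so that
\begin{equation}
z_1=z_0e^{n_1\mu},\qquad z_{a+1}=z_a\,e^{(n_{a+1}-n_a)(\mu-a)} .
\label{act}
\end{equation}
For $v\in\mathcal V$ and small $\epsilon_1$, each $\ln z_a$ differs from this value by at most $1/10$.

\begin{lemma}\label{strays}
Given $\theta'>0$, take $J$ and then $B$ large enough. Then for $\mu\le q$ and $v\ge V-1$, a component of $k$ strays has weight at most $\theta'^{\,k}$. Here the weight includes the activities and the interactions at distances below $\sigma$.
\end{lemma}

\begin{proof}
Let $\bar e=\max|e_a|$, and let $M$ be the largest number of particles that fit in a ball of radius $\sigma$. Passing from $V$ to $v$ costs at most $e^{Mk}$. If the component is a clique, Lemma~\ref{cliques} bounds its binding energy per particle by $(1-1/n_q)(J+\bar e)$. Its weight for $V$ is then at most $e^{k(q+\bar e-J/n_q)}$.

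Otherwise each of its particles $x$ is at distance less than $\sigma$ from a member of a pair of energy $B$. Indeed, if this failed for $x$, all neighbors of $x$ would be within $\Delta$ of $x$. Their neighbors would be within $2\Delta$ of $x$, hence again neighbors of $x$, and the component would be a clique. There are therefore at least $k/2M$ pairs of energy $B$, and the weight is at most $e^{k(q+M(J+\bar e)-B/2M)}$.
\end{proof}

\subsection{Interaction between molecules}\label{int}

Let $w(X,X')$ be the Boltzmann factor between two molecules, set equal to zero if a particle of one is closer than $\sigma$ to a particle of the other. Put $s_{ak}=n_a$ for $k\ge a$ and $s_{ak}=1$ for $k<a$. This is the number of particles of species $a$ that feel the $k$th ripple in phase. We shall see that $w$ averages to
\begin{equation}
W_{ab}=e^{-mn_an_b}\prod_{k=1}^q I_0\big(2\sqrt{c_k}\,s_{ak}s_{bk}\big)^{n_an_b/(s_{ak}s_{bk})},
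\label{W}
\end{equation}
where $I_0(t)=(2\pi)^{-1}\int_0^{2\pi}e^{-t\cos\vartheta}d\vartheta$.

\begin{lemma}\label{tune}
There are $m,c_1,\dots,c_q>0$ such that $W_{aa}=1$ for all $a$, and $W_{ab}<1$ for $a\ne b$.
\end{lemma}

\begin{proof}
The function $u_{ab}=-(\ln W_{ab})/(n_an_b)$ is analytic near $m=0$, $c=0$, and
\[
u_{ab}=m-\sum_kc_ks_{ak}s_{bk}+O(|c|^2).
\]
In terms of $t_a=\sum_{k\ge a}c_k^0$, the linear system $\sum_kc^0_ks_{ak}^2=1$ reads $t_1+(n_a^2-1)t_a=1$. Its unique solution is $t_a=(1-n_1^{-2})/(n_a^2-1)$. This is positive and strictly decreasing in $a$, so all $c_k^0>0$. For small $m>0$ the implicit function theorem gives $c=mc^0+O(m^2)$ with all $u_{aa}=0$. For $a\ne b$ we then have $u_{ab}=\frac m2\sum_kc^0_k(s_{ak}-s_{bk})^2+O(m^2)>0$.
\end{proof}

Fix these values. Define $w^0(X,X')=W_{ab}$ if $|x-x'|<R$, and $w^0=1$ otherwise. This is a Widom-Rowlinson mixture with soft repulsion. Let $\chi$ be the indicator of $|x-x'|\ge\sigma-2\Delta$. Since $w=0$ where $\chi=0$,
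\begin{equation}
w=w^0\chi\,(1+g),\qquad g=(w-w^0\chi)/w^0 .
\label{split}
\end{equation}
Here $\chi g=g$, $1+g\ge0$ and $|g|\le\bar g$, with $\bar g\ge1$ independent of the small lengths. The remainder $g$ is not small pointwise, but it is small in the following sense. Divide space into unit cubes, called \emph{cells}. A molecule belongs to the cell containing its center.

\begin{lemma}\label{ripple}
Given $\sigma$ and $\kappa>0$, choose $\lambda_q,\ell_q,\lambda_{q-1},\dots,\lambda_1,\ell_1$ in this order, each small enough, and take $\epsilon_1$ small. Let $X,X'$ be independent molecules of any species $a,b$, with centers uniform in any two cells (possibly equal) and any rotation invariant laws for the shapes. Then, for all $|f|,|f'|\le1$,
\[
\big|\mathbb E\,f(X)f'(X')\,(w^0g)(X,X')\big|\le\kappa\,\min_{a',b'} W_{a'b'}.
\]
\end{lemma}

\begin{proof}
For fixed shapes, $w^0g=w-w^0\chi$ is a bounded function $D(u)$ of $u=x-x'$, supported in $|u|\le R+2$. By Plancherel's theorem the average over the centers is at most $\|\widehat D\|_\infty$ in modulus. It suffices to make this small outside a set of shapes of small probability. Errors that are small in $L^1(du)$ can be discarded. By (\ref{class}) we may thus take $v=V$.

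In the $k$th ripple, replace $\xi$ by $0$ if $a\le k$, and $\xi'$ by $0$ if $b\le k$. The errors are $O(\ell_a/\lambda_k)$ and $O(\ell_b/\lambda_k)$ respectively. Discarding also two shells of volume $O(\Delta)$, we are left with
\[
\mathbf 1_{\sigma\le|u|<R}\Big(e^{-mn_an_b}\prod_kE_k(u)-W_{ab}\Big),\qquad
E_k=\exp\Big(-2\sqrt{c_k}\,s_{ak}s_{bk}\sum_j\cos\frac{|u-y_{kj}|}{\lambda_k}\Big).
\]
There are $n_an_b/(s_{ak}s_{bk})$ points $y_{kj}$. According to the replacements made, they are the $\xi'_{i'}-\xi_i$, the $-\xi_i$, the $\xi'_{i'}$, or the origin. Let $\bar E_k$ be the mean of $E_k$ when its phases are independent and uniform. Then $W_{ab}=e^{-mn_an_b}\prod_k\bar E_k$, and
\[
\prod_kE_k-\prod_k\bar E_k=\sum_k\Big(\prod_{l<k}\bar E_l\Big)(E_k-\bar E_k)\prod_{l>k}E_l .
\]

Consider the $k$th term. The points $y_j=y_{kj}$ and the amplitude $\psi=\mathbf 1_{\sigma\le|u|<R}\prod_{l>k}E_l$ involve only lengths chosen before $\lambda_k$. The difference of two of the $y_j$ is a uniformly rotated vector of length at least $\ell_{k+1}/2$, plus an independent vector. So the probability that two of them are closer than $\epsilon'$ tends to zero with $\epsilon'$, uniformly in the laws of the shapes. Fix a small $\epsilon'$. The remaining shapes lie in a compact set on which the $y_j$ are distinct and $\psi$ varies continuously in $L^1$.

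Approximate $E_k-\bar E_k$ uniformly by a trigonometric polynomial in the phases, with no constant term. It remains to show, for integers $N_j$ not all zero and $\Phi(u)=\sum_jN_j|u-y_j|$, that
\begin{equation}
\int\psi(u)\,e^{i\Phi(u)/\lambda+ip\cdot u}\,du\longrightarrow0\qquad(\lambda\to0),
\label{osc}
\end{equation}
uniformly in $p\in\mathbb R^d$ and in these shapes. It is enough to consider sequences along which the shapes converge and either $\lambda p\to p_0$ or $\lambda|p|\to\infty$.

In the first case the phase multiplied by $\lambda$ converges to $\Phi+p_0\cdot u$, locally in $C^2$ away from the limiting points $y_j$. This function is real analytic on the complement of those points, which is connected because $d\ge2$. It is not constant, since it has a conical singularity. Its gradient is therefore nonzero on an open set of full measure. Approximate the limiting $\psi$ in $L^1$ by a smooth function compactly supported in that set. One integration by parts gives (\ref{osc}). In the second case the phase divided by $|p|$ has gradient close to a unit vector and bounded second derivatives, locally away from the $y_j$, and the same argument applies.
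\end{proof}

\subsection{Contours}\label{con}

We now show that every departure from a pure ideal gas of molecules has small weight. Cells are indexed by $\mathbb Z^d$ with the maximum norm, and two cells are adjacent if they touch. Molecules in equal or adjacent cells are at distance less than $R$. The \emph{box} of a cell consists of the cells within distance $h=\lceil R\rceil+4$, and contains everything that interacts with that cell. From now on $C$ denotes constants that depend only on $d$ and $q$. We fix a large number $\tau$.

\emph{Types.} Let $z=\max_az_a$. The estimates involve a small $\epsilon_0$, a large $z_*$, and an arbitrary upper bound $z^*\ge z$. We treat two regimes together.

In the \emph{dense} regime, $z\ge z_*$. A cell has type $a$ if it contains molecules and all are of species $a$. Otherwise it has type $0$. The ideal weight of type $a$ is $e^{\phi_a}=e^{z_a}-1$.

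In the \emph{dilute} regime, $z<z_*$ and $\exp(\sum_{a\ge2}z_a)\le1+\epsilon_0$. A cell has type $1$ if it contains no molecule of species $a\ge2$, and type $0$ otherwise. The only nonzero type is then $1$, and $\phi_1=z_1$.

Put $\phi=\max\phi_a$. Let $\pi$ be the grand canonical weight of the molecules in one cell, with pair factors $w^0$, multiplied by $e^{-\phi}$. Each nonzero type has $\pi$-mass at most $1$. If $z_*$ is large, then
\begin{equation}
\pi(\text{type }0)\le\epsilon_0,\qquad
\int_{\text{types }a,b}\prod w^0\;d\pi\,d\pi\le\epsilon_0\quad(a\ne b,\ a,b\ge1),
\label{demix}
\end{equation}
where the product is over pairs between two adjacent cells. In the dilute regime this is immediate. In the dense regime write $e^{-u}=\max_{a\neq b}W_{ab}<1$. Let $k$ count the most numerous species and $l$ the remaining molecules. Apart from the empty cell, both quantities are at most
\[
q\,e^{-\phi}\sum_{k\ge1}\sum_{l=1}^{qk}\frac{z^k(qz)^l}{k!\,l!}e^{-ukl}.
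\]
The terms with $k\ge\sqrt z$ sum to at most $e^z[\exp(qze^{-u\sqrt z})-1]$, and the others to $e^{O(\sqrt z\ln z)}$. Both are $o(e^\phi)$, which proves (\ref{demix}).

\emph{Expansion.} Assign each pair of molecules to the lexicographically first of its cells. Call a cell \emph{overfull} if it contains more molecules than the largest number $N_\sigma$ allowed by mutual distances $\ge\sigma/2$. Such a cell forces some $\chi$ to vanish. With products over the pairs assigned to cell $i$, define
\[
H_i=\prod\chi-1,\qquad G_i=\Big(\prod(1+g)-1\Big)\mathbf 1\{\text{no overfull cell in the box of }i\}.
\]
Then $|H_i|\le1$ and $|G_i|\le Q:=(1+\bar g)^{(2h+1)^dN_\sigma^2}$.

Let $\Psi$ collect the activities of the strays and all interactions involving them. Include in $\Psi$ the constraints that strays stay at distance $\ge\sigma$ from molecules, that no component of strays is a molecule, and that no cell in the box of a stray is overfull. Each stray then interacts through the tail with a number of particles bounded independently of $J$ and $B$. By Lemma~\ref{strays} we can therefore arrange, for any $\theta\in(0,1)$, that $\Psi\le\theta^{\,\text{number of strays}}$.

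To handle observables we also allow factors $1+T_i$. Here $T_i$ is a real function of the contents of the cells within some distance $h'$ of $i$, with $|T_i|\le\theta^{(2h'+1)^d}$. By (\ref{split}), the exact weight relative to ideal molecules and to strays of unit activity is
\begin{equation}
\Psi\,\prod w^0\,\prod_i(1+H_i)(1+G_i)(1+T_i).
\label{weight}
\end{equation}
Every factor is nonnegative.

Expand the last product. A \emph{term} is specified by the types of all cells, the set $A_S$ of cells containing strays, and the sets $A_H,A_G,A_T$ where $H_i,G_i,T_i$ are selected. Let $A_0$ consist of the cells of type $0$ and the cells of nonzero type adjacent to a different nonzero type. The \emph{support} of the term is the union of the boxes of the cells in these five sets, with radius $h'$ used for $A_T$.

If $w^0\ne1$ for a pair, a shortest path between its cells meets $A_0$, so both cells lie in one box of the support. Consequently the integral of a term factorizes over the connected components of its support. Each cell outside the support contributes $e^{\phi_a}$, where $a$ is its type.

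We use the standard geometry of contours~\cite{fv}. If a set of cells and its complement are both connected, then the cells of the set adjacent to the complement are connected~\cite{timar}. For a component of the support, the type is thus constant along the boundary of each component of its complement. We call this type the \emph{label}. A \emph{contour} $\gamma$ is a connected support together with these labels. Its number of cells is $|\gamma|$, and its \emph{holes} are the bounded components of its complement. Its weight $\Omega(\gamma)$ is the sum of the integrals over $\gamma$ of all terms that produce it. The weight is real but may be negative.

\begin{lemma}\label{peierls}
Given $\tau$, choose $\epsilon_0$ small and $z_*$ large. Given also $z^*$, choose $\sigma$, then $\kappa$, then $\theta$ small. Then $|\Omega(\gamma)|\le e^{(\phi-\tau)|\gamma|}$ for every contour.
\end{lemma}

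\begin{proof}
Let $I$ be the integral of one term multiplied by $e^{-\phi|\gamma|}$, and put $n_*=|A_S|+(2h'+1)^d|A_T|$. We claim that
\begin{equation}
|I|\le Q^{|A_G|}(2\theta)^{n_*}\min\Big\{\epsilon_0^{|A_0|/C},\ \epsilon_0^{|A_H|/C},\ 2^{|A_H|}\kappa^{|A_G|/C-Cn_*}\Big\}.
\label{three}
\end{equation}
The prefactor comes from the bounds on $G_i$ and $T_i$, and from the integral over strays, which gives at most $e^\theta-1\le2\theta$ per cell of $A_S$. Molecules are integrated with $\pi$ in each cell.

For the first bound, choose at least $5^{-d}|A_0|$ cells of $A_0$ with disjoint neighborhoods of radius one. Apply (\ref{demix}) to each, and bound the other factors $w^0$ and $|H_i|$ by $1$.

For the second, choose cells of $A_H$ in the same way. If $H_i\neq0$, a molecule in $i$ has another within distance $\sigma$. In the neighborhood of $i$ this event has mass at most $e^{3^dqz^*}(qz^*)^2(2\sigma)^d$, which is less than $\epsilon_0$ for small $\sigma$.

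The third bound adapts the counting lemma of graph limit theory~\cite{lovasz}. Discard the cells of $A_G$ whose boxes meet a box of $A_S$ or $A_T$. From the rest choose a maximal set $A'$ with mutual distances greater than $3h$. Then $|A'|\ge|A_G|/C-Cn_*$. Fix the strays and the number of molecules of each species in each cell. This fixes all types, all indicators of overfull cells, and the factors $w^0$ within cells. The molecules are now independent, as in Lemma~\ref{ripple}.

Write each selected $H_i$ as its two terms, and each selected $G_i$ as a sum of nonempty products of factors $g$. The bounds $|g|\le\bar g$ on the resulting products add up to at most $2^{|A_H|}Q^{|A_G|}$. In each product choose, for every $i\in A'$, one factor $g(X_i,X_i')$ coming from $G_i$, and fix all other molecules. Chosen molecules with different $i$ do not interact, and $\Psi$ and the selected $T_j$ do not depend on them. The integral therefore factorizes over $A'$.

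In the $i$th integral, the only factor that depends on both molecules is $w^0g$, because $\chi g=g$. If they share a cell it is $g=w^0g/W_{ab}$ instead, since $w^0$ was included in $\pi$. In either case Lemma~\ref{ripple} gives a factor $\kappa$. This proves (\ref{three}).

Bound the minimum in (\ref{three}) by the geometric mean. Each unit of $|A_0|$, $|A_H|$, $|A_G|$ and $n_*$ then carries, respectively, the factor
\[
\epsilon_0^{1/(3C)},\qquad 2^{1/3}\epsilon_0^{1/(3C)},\qquad Q\kappa^{1/(3C)},\qquad 2\theta\kappa^{-C/3}.
\]
The constant $Q$ depends on $\sigma$ but not on $\kappa$, so the stated order of choices makes all four as small as we wish. Finally, $|\gamma|\le C(|A_0|+|A_H|+|A_G|+n_*)$, and at most $[16(q+1)]^{|\gamma|}$ terms produce $\gamma$.
\end{proof}

\emph{Choice of parameters.} Take $z_0$ so large that every $\mu\ge0$ is in the dense regime and every $\mu$ with $z<z_*$ is in the dilute regime. This is possible by (\ref{act}): the inequality $z_1<z_*$ forces $\mu\to-\infty$ as $z_0\to\infty$, and then $z_a\le z_*e^{\mu}$ for $a\ge2$. Let $z^*$ be four times the largest activity (\ref{act}) at $\mu=q$. The complete order of choices is
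\[
(L_a),\ \ (m,c_k),\ \ \tau,\ \ \epsilon_0,\ \ z_*,\ \ z_0,\ \ \sigma,\ \ \kappa,\ \ \theta,\ \ \lambda_q,\ell_q,\dots,\lambda_1,\ell_1,\ \ \delta,\ \ (e_a),\ \ J,\ \ B,\ \ \epsilon_1 .
\]
We arrange the bound on $\Psi$ with $\theta/2$ in place of $\theta$. Lemma~\ref{peierls} then holds for all $v\in\mathcal V$ and $\mu\le q$. In the dense regime it still holds if the weight of every molecule and stray is multiplied by a common factor in $[1,2]$. The further conditions on $\tau$ and $z_*$ met below involve only $d$, $q$ and $n_q$.

\subsection{Stable phases}\label{sta}

Let $\Lambda$ be a finite set of cells with connected complement, and $\partial\Lambda$ the set of its cells adjacent to the complement. Assign type $a$ to all outside cells. Let $Z_a(\Lambda)$ be the sum of the integrals over $\Lambda$ of the terms supported in $\Lambda\setminus\partial\Lambda$.

Resumming, $Z_a(\Lambda)$ is the integral of (\ref{weight}) with two changes near the boundary: types and strays are restricted, and some factors $1+H_i$, $1+G_i$, $1+T_i$ are omitted. The integrand is nonnegative. It is positive when there are no strays and each cell has just one molecule, of species $a$ and near its center. Hence $Z_a(\Lambda)>0$, and it normalizes a probability measure $\nu_{a,\Lambda}$. Away from the boundary the weight is the true one, and the division into molecules and strays is determined locally by the particles. So $\nu_{a,\Lambda}$ has the Gibbs conditional distributions there.

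For a contour with outer label $a$, whose holes $A$ have labels $b(A)$, set
\begin{equation}
K(\gamma)=\Omega(\gamma)e^{-\phi_a|\gamma|}\prod_{A}\frac{Z_{b(A)}(A)}{Z_a(A)} .
\label{K}
\end{equation}
Summing over external contours and iterating gives $Z_a(\Lambda)=e^{\phi_a|\Lambda|}\,\Xi(\Lambda)$. Here $\Xi(\Lambda)=\sum\prod K(\gamma)$, summed over families of non-touching contours in $\Lambda\setminus\partial\Lambda$ with outer label $a$.

We use the following standard consequence of the Koteck\'y-Preiss theorem~\cite{kp,fv}. Suppose that $|K(\gamma)|\le e^{-\tau|\gamma|/2}$ and $\tau\ge C$. Then $\ln\Xi(\Lambda)$ is an absolutely convergent sum over connected clusters of contours. For $n\ge1$, the clusters of total size at least $n$ that cover or surround a given cell have total absolute weight at most $e^{-\tau n/4}$. For translation invariant weights there is consequently a number $\psi$ such that, for every finite $\Lambda$,
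\begin{equation}
\big|\ln\Xi(\Lambda)-\psi|\Lambda|\big|\le\epsilon|\partial\Lambda|,\qquad|\psi|\le\epsilon:=e^{-\tau/4}.
\label{ce}
\end{equation}

For now take $1+T_i=e^{tF_i}$, where the $F_i$ are the translates of a bounded local observable and $t$ is small or zero. Truncate each $K(\gamma)$ to the interval $[-e^{-\tau|\gamma|/2},e^{-\tau|\gamma|/2}]$. Let $\psi_a$ be the resulting value of $\psi$ for outer label $a$, and put
\[
p_a=\phi_a+\psi_a,\qquad p=\max_ap_a .
\]
By uniform convergence, $p_a$ is continuous in $\mu$, $t$ and the well depths, within each regime. Call $a$ \emph{stable} if $p_a=p$. The next lemma is Zahradn\'ik's argument~\cite{z,fv}. We include it to make clear that the signs of the $\Omega(\gamma)$ play no role (see also Ref.~\cite{bi}).

\begin{lemma}\label{zah}
For every label $b$, $Z_b(\Lambda)\le e^{p|\Lambda|+|\partial\Lambda|}$. If $a$ is stable, its contours obey $|K(\gamma)|\le e^{-(\tau-C)|\gamma|}$, and $Z_a(\Lambda)\ge e^{p|\Lambda|-|\partial\Lambda|}$.
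\end{lemma}

\begin{proof}
We prove the first bound by induction on $|\Lambda|$. Put $\alpha=p-p_b$. Let $\operatorname{diam}\gamma$ be the side of the smallest cube containing $\gamma$. Call a contour with outer label $b$ \emph{small} if $\alpha\operatorname{diam}\gamma\le1$, and \emph{large} otherwise. The holes of any contour satisfy $\sum|A|\le|\gamma|\operatorname{diam}\gamma$ and $\sum|\partial A|\le3^d|\gamma|$.

Let $\gamma\subset\Lambda$ be small. The contours in its holes are small too, and by a second induction on the size of the holes they are not truncated. Thus $Z_b(A)\ge e^{p_b|A|-|\partial A|}$ by (\ref{ce}). Also $\phi-\phi_b\le\alpha+2\epsilon\le2$. Using the induction hypothesis in the numerator of (\ref{K}),
\[
|K(\gamma)|\le\exp\Big[(2-\tau)|\gamma|+\sum_A\big(\alpha|A|+2|\partial A|\big)\Big]\le e^{-(\tau-C)|\gamma|}.
\]
So $\gamma$ is not truncated either. If $\alpha=0$ all contours are small, and all the assertions follow from (\ref{ce}).

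Let $\alpha>0$. Large contours have $|\gamma|>1/\alpha$, so deleting them changes $\psi_b$ by at most $e^{-\tau/(4\alpha)}\le\alpha/2$. In $Z_b(\Lambda)$ fix the family $\Gamma$ of large external contours. Let $E$ be the part of $\Lambda$ outside them and their holes. Apply (\ref{ce}) to the small contours in $E$, and the induction hypothesis to the holes. This gives
\[
Z_b(\Lambda)\le e^{p|\Lambda|+\epsilon|\partial\Lambda|}\sum_\Gamma e^{-\alpha|E|/2}\prod_{\gamma\in\Gamma}e^{-(\tau-C)|\gamma|}.
\]
Let $\Xi^*$ and $\psi^*$ refer to an auxiliary system of large contours with weights $e^{-\tau|\gamma|/2}$. Then $0\le\psi^*\le\alpha/2$, and by (\ref{ce})
\[
e^{-\alpha|E|/2}\le e^{-\psi^*|E|}\le e^{-\psi^*|\Lambda|}\prod_{\gamma\in\Gamma}\Big(e^{C|\gamma|}\prod_A\Xi^*(A)\Big).
\]
The sum over $\Gamma$ is therefore at most $e^{-\psi^*|\Lambda|}\Xi^*(\Lambda)\le e^{\epsilon|\partial\Lambda|}$. This closes the induction.
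\end{proof}

We next construct the state of a stable label $a$, by inserting a factor $f$ into the weight. Two kinds are needed. The first is $f=1+T$, or a product of two such factors, where $T$ is local and at most one eighth of the size allowed for the $T_i$. It is absorbed into the $T_i$ at one or two cells, and we put $\langle f\rangle_a=1$. The second is a function $1\le f\le2$ of the numbers of molecules in one cell. It at most doubles the bound of Lemma~\ref{peierls}, and it multiplies the ideal weight of that cell by its ideal average $\langle f\rangle_a$ in type $a$.

By positivity, either insertion changes each $Z_b(A)$ by a factor between $1/2$ and $2$. The modified weights (\ref{K}) thus still obey $|K(\gamma)|\le e^{-\tau|\gamma|/2}$. They are unchanged unless $\gamma$ covers or surrounds an insertion cell. For large cubes $\Lambda$ we obtain
\begin{equation}
\ln\nu_{a,\Lambda}(f)=\ln\langle f\rangle_a+\sum_{\text{clusters}}(\text{modified weight}-\text{original weight}),
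\label{insert}
\end{equation}
where only clusters covering or surrounding an insertion cell contribute.

Every bounded local observable is a multiple of an admissible $T$. So (\ref{insert}) shows that $\nu_{a,\Lambda}$ converges locally in total variation, with an error controlled by the distance to $\partial\Lambda$. The limit $\nu_a$ is a $\mathbb Z^d$-invariant Gibbs state. Its local expectations are continuous in $t$ on the set where $a$ is stable.

Finally, let $f,f'$ be factors $1+T$ at cells $i,j$. Only clusters that cover or surround both cells contribute to $\ln\nu_a(ff')-\ln\nu_a(f)-\ln\nu_a(f')$, and these have size at least $|i-j|$. For bounded observables $F,F'$ depending on the cells within $h'$ of $i$ and of $j$, it follows that
\begin{equation}
|\nu_a(FF')-\nu_a(F)\nu_a(F')|\le \mathrm{const}(h',\theta)\,\|F\|_\infty\|F'\|_\infty\,e^{-\tau|i-j|/4}.
\label{decay}
\end{equation}

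\subsection{Liquid-liquid coexistence}\label{coe}

Set $t=0$, and let $a$ be stable in the dense regime. Then $z-z_a\le\phi-\phi_a\le2\epsilon$ and $|p-z|\le1$. We claim that the particle density of $\nu_a$ satisfies
\begin{equation}
\tfrac12n_az\le\rho_a\le2n_az .
\label{density}
\end{equation}

Put $\eta=1/(4n_q)$. Let $\mathcal E$ be the event that a given cell contains at least $(1-\eta/2)z$ molecules of species $a$, and apply (\ref{insert}) to $f=1+\mathbf 1_{\mathcal E}$. The ideal law is Poisson with mean $z_a\ge z-1$, conditioned to be nonzero, so $\langle f\rangle_a\to2$ as $z_*\to\infty$. The cluster sum is at most $2\epsilon$ in modulus. For large $\tau$ and $z_*$ we get $\nu_a(\mathcal E)\ge1-\eta/2$. The mean number of molecules of species $a$ per cell is therefore at least $(1-\eta)z$.

For an upper bound, multiply the weight of every molecule and every stray by $e^s$, with $s=\eta/2$. Let $\mathcal N$ be the total number of these objects. Lemma~\ref{zah}, applied to both systems, gives
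\[
\ln\nu_{a,\Lambda}(e^{s\mathcal N})\le[(e^s-1)z+2]\,|\Lambda|+2|\partial\Lambda| .
\]
By Jensen's inequality, the mean number of objects per cell in $\nu_a$ is at most $(1+s)z+2/s$. This is at most $(1+\eta)z$ if $z_*\ge8/\eta^2$. Objects other than molecules of species $a$ thus contribute at most $2\eta zn_q=z/2$ to the particle density. This proves (\ref{density}).

We also need a standard monotonicity property. Let $\nu$ and $\nu'$ be $\mathbb Z^d$-invariant Gibbs states, without and with an extra weight $\exp\sum_iF_i$, where $F$ is bounded and local. Then
\begin{equation}
\nu(F)\le\nu'(F).
\label{mono}
\end{equation}
Indeed, the interaction has a hard core and finite range and is bounded below, so boundary conditions change the logarithm of a partition function only by a surface term. Hence $|\Lambda|^{-1}\ln\nu(\exp\sum_{i\in\Lambda}F_i)$ tends to the difference of the two pressures. By Jensen's inequality this difference is at least $\nu(F)$. Exchanging the two systems shows that it is at most $\nu'(F)$. In particular, the density cannot decrease when $\mu$ increases.

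Now we follow the isotherm. In the dense regime a stable label has $z_a\ge z-1$, and in the dilute regime there is only one label. By (\ref{act}), only $1$ is stable for $\mu\le1/2$, and only $q$ is stable for $q-1/2\le\mu\le q$. On $[a-\frac12,a+\frac12]$, with $1\le a<q$, only $a$ and $a+1$ can be stable. Only $a$ is stable at the left end, and only $a+1$ at the right end. Their sets of stability are closed and cover the interval, so they meet at an interior point $\mu_a$.

Suppose that $a+1$ were stable at $\mu'$ and $a$ at $\mu''>\mu'$. By repeated bisection we could take $\mu''-\mu'$ arbitrarily small. Then (\ref{density}) and $n_{a+1}\ge8n_a$ would give a larger density at $\mu'$ than at $\mu''$, contradicting (\ref{mono}). Hence $\mu_a$ is unique, and $a$ is stable exactly for $\mu_{a-1}\le\mu\le\mu_a$. At $\mu_a$ both $\nu_a$ and $\nu_{a+1}$ are equilibrium states, and
\[
\rho_{a+1}\ge\tfrac12n_{a+1}z\ge4n_az\ge2\rho_a .
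\]
This proves (b), once we know that these states are fluids.

\subsection{Absence of crystals}\label{cry}

Fix $\mu\le q$, and let $\nu$ be any $\mathbb Z^d$-invariant Gibbs state. Given a bounded local $F$, perturb the system by $\exp(t\sum_iF_i)$. Some label $b$ is stable along a sequence $t\downarrow0$, and by continuity it is stable at $t=0$. Apply (\ref{mono}) with $\nu'$ the state of $b$ in the perturbed system, and let $t\to0$. We find
\[
\nu(F)\le\max_{b\ \text{stable}}\nu_b(F)\qquad\text{for every bounded local }F .
\]
By the separation theorem for convex sets, $\nu$ is a mixture of the finitely many stable states $\nu_b$.

This also removes any trace of the cells. By (\ref{decay}) each $\nu_b$ is mixing, hence ergodic under $\mathbb Z^d$. Its translate by any real vector is an ergodic $\mathbb Z^d$-invariant Gibbs state, so it is one of the stable states. Simultaneously stable states have different densities by (\ref{density}), so the translate is $\nu_b$ itself. A rotated or reflected copy of $\nu_b$ is then translation invariant and, by (\ref{decay}), mixing. The same argument identifies it with $\nu_b$. Thus $\nu_b$ is a fluid, which proves (a) and completes (b).

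Now let $\nu$ be a Gibbs state invariant under an arbitrary lattice. The average of its translates over a unit cell of that lattice is translation invariant, and so is a mixture of the stable $\nu_b$. These are ergodic under that lattice too, by (\ref{decay}). By uniqueness of the ergodic decomposition, almost every translate of $\nu$ is a mixture of the same $\nu_b$. Since they are translation invariant, $\nu$ is such a mixture. This proves (c).

For the last assertion of the theorem take $v=V$ and $\mu=0$. Instead of imposing (\ref{act}), fix $z_1=z_0$ and let $e_2,\dots,e_q$ vary so that each $z_a$ ranges over $[z_0-1,z_0+1]$. The $e_a$ stay bounded, so one choice of $J$ and $B$ serves throughout. The continuous function $p_a-p_1$ is negative on the face $z_a=z_0-1$ and positive on the face $z_a=z_0+1$. By the Poincar\'e-Miranda theorem these $q-1$ functions have a common zero. There all $q$ labels are stable, and the arguments above give $q$ fluids of different densities. For $q=3$ this is a triple point of three fluids, like the gas-liquid-liquid point found numerically in Ref.~\cite{jagla}. The proof of the theorem is complete.

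\section{Conclusions}

We have proved that identical rigid spheres with an isotropic pair potential of finite range can have any prescribed number of liquid phases, in every dimension $d\ge2$. The transitions are of first order and persist over an interval of temperatures. From zero activity to beyond the last transition, the only periodic equilibrium states are these fluids and their mixtures. The possibility indicated by the simulations of Ref.~\cite{jagla} is thus a theorem, with no need for a list of candidate crystals or a freezing criterion. Compared with Ref.~\cite{openai}, the range is finite, the number of transitions is arbitrary, and the phases are identified.

The price is an artificial potential. Its length scales are widely separated, and we have not estimated them or the width of the temperature interval. Its liquids are molecular. They are dense on the scale of the interaction range, as in the Widom-Rowlinson model, while the hard cores fill little of the volume. We have not treated the ramp potential itself, critical points, or nonperiodic states such as those with an interface.

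\end{document}
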